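\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\g}{\mathfrak g}
\newcommand{\eps}{\epsilon}
\newcommand{\cyc}{\mathrm{c}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Optimal almost covering by integral matrices of given determinant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$, and let $m$ tend to infinity through any sequence of integers, for instance the primes. We prove that, outside a set whose measure tends to zero, every element of a given compact subset of $\SL_n(\R)$ lies within $m^{-1/(n+1)+\eps}$ of $m^{-1/n}B$ for some integral matrix $B$ of determinant $m$. The exponent is best possible. This settles the almost-all form of the approximation problem of Tijdeman and Harman, which was raised by Kamber and Varj\'u.

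For $n\ge3$ we also show that the sublattices of $\Z^n$ of index $m$ equidistribute at the optimal rate: their Wasserstein distance from the Haar measure on the space of lattices is $m^{-1/(n+1)+o(1)}$. All results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Fix $n\ge2$ and put $G=\SL_n(\R)$. An integral matrix $B$ of determinant $m\ge1$ gives a point $m^{-1/n}B$ of $G$. Tijdeman \cite{Tij} (for $n=2$) and Harman \cite{Har} studied how well a bounded element of $G$ can be approximated by these points when $m$ is prescribed. Harman showed that for $n\ge3$ every such element has an approximation with error $O(m^{-1/(4n)+\eps})$. For $n=2$, Sardari \cite{Sar} obtained $O(m^{-1/6+\eps})$.

A compact subset of $G$ contains $O(m^{n-1+\eps})$ of the points, and $G$ has dimension $n^2-1$. So the natural scale of the problem is
\[
\rho=m^{-1/(n+1)}.
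\]
Indeed, the balls of radius $m^{-\delta}\rho$ around the points cover a part of the compact set of measure only $O(m^{-(n^2-1)\delta+\eps})$. One cannot approximate \emph{every} matrix at this scale: Harman showed that for certain $m$ the identity has no approximation better than $m^{-1/(2n)+o(1)}$. Kamber and Varj\'u \cite[\S1]{KV} suggested that the scale $\rho$ may nevertheless suffice for \emph{almost all} matrices, and noted that this was unknown even for $n=2$.

The usual approach is through the norm of the $m$-th Hecke operator. The bounds of Clozel, Oh and Ullmo \cite{COU} give almost covering at scale $m^{-1/(n^2-1)+\eps}$ for $n\ge3$. Because of Eisenstein series, these operator bounds would not improve under the Ramanujan conjecture. For $n=2$, the Kim--Sarnak bound \cite{KS} gives the scale $m^{-25/96+\eps}$. The closest earlier work is that of Ghosh, Gorodnik and Nevo \cite{GGN} and of Jana and Kamber \cite{JK}, which corresponds to $m=p^{nk}$ with $p$ a fixed prime. Jana and Kamber work on the symmetric space of $G$ with a generic base point. There they reach the optimal exponent for $n=2,3$, come within a factor $1+O(1/n)$ of it in general, and reach it for all $n$ under Sarnak's density hypothesis.

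\subsection{The main result}
We answer the question of Kamber and Varj\'u for all $n$ and $m$. Throughout the paper we put
\[
\beta=\tfrac12\quad\text{if }n=2,\qquad\beta=1\quad\text{if }n\ge3,
\]
and we write $\|\cdot\|$ for the operator norm.

\medskip
\noindent\textbf{Theorem A.} (see Section \ref{s:cover}) \emph{Let $n\ge2$, let $\Omega\subset G$ be compact and let $0<\delta\le\frac1{n+1}$. For every positive integer $m$, and all $g\in\Omega$ outside a set of Haar measure $O_{\Omega,\delta,\eps}(m^{-2\beta\delta+\eps})$, there is a matrix $B\in M_n(\Z)$ with}
\[
\det B=m,\qquad\|m^{-1/n}B-g\|\le m^{-\frac1{n+1}+\delta}.
\]

Theorem A is a consequence of Theorem \ref{t:main}, which gives an asymptotic formula for the smoothly weighted number of such $B$, for almost all $g$.

\subsection{The space of lattices and an application to optimal transport}
Let $X=G/\SL_n(\Z)$ be the space of lattices of covolume one in $\R^n$, and let $\mu$ be its invariant probability measure. For $L\in X$, let $\mu_{m,L}$ be the distribution of $m^{-1/n}\Lambda$, where $\Lambda$ is a uniformly random sublattice of $L$ of index $m$. It is known that $\mu_{m,L}\to\mu$; see \cite{COU,GM}.

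A right-invariant Riemannian metric on $G$ induces a metric on $X$. The Wasserstein distance $W_1$ between two probability measures on $X$ is the infimum of the expected distance over all couplings of the two measures. See \cite{BG,Hum} for its recent use in other arithmetic equidistribution problems.

\medskip
\noindent\textbf{Theorem B.} (see Section \ref{s:transport}) \emph{Let $n\ge3$ and let $\cC\subset X$ be compact. For all $L\in\cC$ and all positive integers $m$,}
\[
m^{-\frac1{n+1}-\eps}\ll_\eps W_1(\mu_{m,L},\mu)\ll_{\cC,\eps}m^{-\frac1{n+1}+\eps}.
\]

The lower bound holds for any measure with as few atoms as $\mu_{m,L}$. So, up to a factor $m^\eps$, Hecke points approximate $\mu$ as well as any set of the same size can. The operator norm bound gives only the exponent $1/(n^2-1)$ here.

\subsection{Key ideas}
The proof has two steps. The first is a sharp upper bound for the number of pairs of nearby Hecke points, in the spirit of Sarnak and Xue \cite{SX}. Such a pair differs by $1+A$, where $A$ is a small rational matrix. We sort these matrices by characteristic polynomial and average over the base lattice, which turns the count into a sum of volumes over integral conjugacy classes. It is enough to treat sublattices with a single non-trivial invariant factor. For these, an invertible $A$ always has a cyclic vector, and marking a suitable one embeds the set of classes in the set of ideals of $\Z[t]$. Singular matrices are handled by induction on $n$.

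Unfolding with an auxiliary vector goes back to Jacquet and Zagier \cite{JZ}, and the relation between orbital integrals and ideal counts was developed by Yun \cite{Yun}. For recent uniform counts of \emph{integral} matrices with given characteristic polynomial, see \cite{BGS,Hab}.

The count shows that the density of the Hecke points, smoothed at scale $\rho$, has $L^2$-norm $m^{o(1)}$. By itself this only implies that a proportion $m^{-o(1)}$ of the space is covered. For powers of a fixed prime one would now increase the exponent slightly and use the spectral gap, as in \cite{GK,JK}. This is not possible when $m$ is prime.

Our second step is therefore an amplification at the real place, with the Hecke operator kept fixed. A test function that oscillates at scale $r$ has about $(r/\rho)^{2\beta}$ almost orthogonal translates, all of them smooth at scale $\rho$. Bessel's inequality then saves this factor in the variance. Unipotent translates are used to amplify in the work of Venkatesh \cite{Ven}, and our passage from an average over base points to a single one is related to an argument of Bernstein and Reznikov \cite{BR}.

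\subsection{Additional remarks}
The only input from the theory of automorphic forms is the operator bound \eqref{e:cou}, which we use at scale $1$ only. We do not prove Theorem B for $n=2$, where it would follow from the Ramanujan conjecture. We also make no claim about the best exponent for approximating every matrix.

Implied constants may depend on $n$ and on $\eps$, and the value of $\eps>0$ may change from line to line.

\section{A counting problem for rational matrices}\label{s:count}

\subsection{A lemma on ideals of $\Z[t]$}
We use the following formula of Lustig \cite{Lus}; see also \cite{Lyn}. If $R$ is a two-dimensional regular local ring whose residue field has $q$ elements, then
\begin{equation}\label{e:lustig}
\sum_I[R:I]^{-s}=\prod_{j\ge1}(1-q^{j-1-js})^{-1}\qquad(s>1),
\end{equation}
where $I$ runs over the ideals of finite index.

\begin{lemma}\label{l:ideals}
Let $F\in\Z[t]$ have degree $k$ and leading coefficient $m\ge1$. Then
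\[
\sum_{I\ni F}[\Z[t]:I]^{-1-\eps}\ll_{k,\eps}m^\eps,
\]
where $I$ runs over the ideals of finite index that contain $F$.
\end{lemma}

\begin{proof}
The ring $\Z[t]/I$ is the product of its localizations at maximal ideals $\mathfrak m\ni F$. Put $q_{\mathfrak m}=[\Z[t]:\mathfrak m]$. By \eqref{e:lustig}, the sum is at most $\exp(O_\eps(\sum_{\mathfrak m\ni F}q_{\mathfrak m}^{-1-\eps}))$. Above a prime $p\nmid m$ there are at most $k$ such $\mathfrak m$, so these primes together contribute $O_{k,\eps}(1)$ to the last sum. Above any prime $p$ there are at most $p^j$ maximal ideals with $q_{\mathfrak m}=p^j$. So each $p\mid m$ contributes at most $\sum_{j\ge1}p^{-j\eps}\ll_\eps1$. Finally, $C^{\omega(m)}\ll_{C,\eps}m^\eps$ for any $C$, where $\omega(m)$ is the number of prime divisors of $m$.
\end{proof}

\subsection{Spaces of lattices}
Let $X_k=\SL_k(\R)/\SL_k(\Z)$, with the Haar measure on $\SL_k(\R)$ normalized so that $X_k$ has volume one. For $Y\ge2$, let $X_k(Y)$ be the set of lattices with no non-zero vector shorter than $1/Y$. A lattice of rank $k$ has
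\[
\sigma_k(m)=\sum_{a_0\cdots a_{k-1}=m}\ \prod_ia_i^{k-1-i}\ll m^{k-1+\eps}
\]
sublattices of index $m$. This formula also gives $\sum_{a\le D}\sigma_k(a)a^{1-k}\ll D$.

We recall the standard unfolding formula for a maximal parabolic subgroup. Let $k=j+l$ with $j,l\ge1$. Let $\Phi\ge0$ be a measurable, isometry-invariant function of a lattice $L$ and a primitive sublattice $L_1$ of rank $j$. Then
\begin{equation}\label{e:unfold}
\int_{X_k}\sum_{L_1\subset L}\Phi(L,L_1)\,dL=c_{j,l}\int_0^\infty\int_{X_l}\int_{X_j}\int_{\mathbb T}\Phi(L_z,L_1)\,dz\,dL_1\,dL_2\ h^k\frac{dh}h.
\end{equation}
On the right, $L_1\subset\R^j$ and $L_2\subset\R^l$ are rescaled to have covolumes $h$ and $h^{-1}$. The measure $dz$ is the Haar probability measure on the torus $\mathbb T=\Hom(\R^l,\R^j)/\Hom(L_2,L_1)$, and
\[
L_z=\{(x+zy,\,y):x\in L_1,\ y\in L_2\}.
\]
The factor $h^k$ is the modular character of the parabolic subgroup.

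\begin{lemma}\label{l:mean}
Let $\Lambda_0$ be a Euclidean lattice of rank $i\le j$. On average over the lattices $L_1\subset\R^j$ of covolume $h$, the number of injective homomorphisms $C:\Lambda_0\to L_1$ with $\|C\|\le r$ is $\ll_j(r^i\covol\Lambda_0)^jh^{-i}$.
\end{lemma}

\begin{proof}
The case $i=0$ is trivial. Otherwise we may rescale so that $h=\covol\Lambda_0=1$. For $i<j$, the mean value theorem of Siegel and Rogers \cite{Sie,Rog} says that the average of a sum over linearly independent $i$-tuples of lattice vectors equals the corresponding integral over $(\R^j)^i$. This gives the bound $O(r^{ij})$.

For $i=j$, write $\Lambda_0=g_0\Z^j$ and $L_1=g\Z^j$. Then $C=gBg_0^{-1}$, where $B$ is integral and $1\le a=|\det B|\le r^j$. For each $a$ the matrices $B$ form $2\sigma_j(a)$ orbits under left multiplication by $\SL_j(\Z)$. Each orbit unfolds to the volume of $\{g:\|g\|\le ra^{-1/j}\}$. The norm ball of radius $T$ in $\SL_j(\R)$ has volume $O(T^{j(j-1)})$ \cite{DRS}. So the total is $\ll\sum_{a\le r^j}\sigma_j(a)(r^j/a)^{j-1}\ll r^{j^2}$.
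\end{proof}

\begin{definition}
An \emph{$m$-pair} on a lattice $L$ is a pair $(\Lambda,A)$, where $\Lambda\subset L$ is a sublattice with $L/\Lambda$ cyclic of order $m$, and $A$ is an endomorphism of $L\otimes\Q$ with $A\Lambda\subset L$.
\end{definition}

Let $P$ be the characteristic polynomial of $A$. Choose bases of $\Lambda$ and $L$, and let $B$ and $E$ be the integral matrices of the inclusion $\Lambda\to L$ and of $A:\Lambda\to L$. Then $mP(t)=\pm\det(tB-E)$, so $mP\in\Z[t]$.

For a Euclidean lattice $L$, let $N_P(L;m,r)$ be the number of $m$-pairs with $\|A\|\le r$ and characteristic polynomial $P$. Let $N(L;m,r)$ be the number of $m$-pairs with $\|A\|\le r$ and $\det(1+A)=1$. Neither number changes when $L$ is rescaled. Our counting results are as follows.

\begin{proposition}\label{p:count}
For $\rho\le r\le\frac12$ and $Y\ge2$ we have
\[
\int_{X_n(Y)}N(L;m,r)\,dL\ll(mY)^\eps\,m^{2n-2}\,r^{n^2-1}.
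\]
\end{proposition}

\begin{proposition}\label{p:poly}
Let $P\in\Q[t]$ be monic of degree $k\ge1$, and let $s$ be its order of vanishing at $0$. For $0<r\le\frac12$ and $Y\ge2$ we have, uniformly in $P$,
\[
\int_{X_k(Y)}N_P(L;m,r)\,dL\ll_{k,\eps}(mY)^\eps\,m^{k-1}\,r^{\binom k2-\binom s2}.
\]
\end{proposition}

\begin{proof}[Deduction of Proposition \ref{p:count}]
Write the characteristic polynomial of $A$ as $t^n+a_1t^{n-1}+\dots+a_n$. Then $ma_i\in\Z$ and $a_i\ll r^i$. The condition $\det(1+A)=1$ reads $a_1=a_2-a_3+\cdots$. Hence either $s=n$ or $s\le n-2$. The case $s=n$ contributes $\ll(mY)^\eps m^{n-1}$.

Let $s\le n-2$. Since $mr^i\ge1$ for $i\le n$, there are $\ll\prod_{i=2}^{n-s}mr^i$ possible polynomials. We have
\[
\binom n2-\binom s2+\sum_{i=2}^{n-s}i=s+(n+1)(n-s-1),
\]
so they contribute $\ll(mY)^\eps m^{n-1}r^s(mr^{n+1})^{n-s-1}$. As $mr^{n+1}\ge1$, every contribution is $\ll(mY)^\eps m^{n-1}(mr^{n+1})^{n-1}$.
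\end{proof}

\subsection{Proof of Proposition \ref{p:poly} in the invertible case}
Here we assume that $s=0$. A \emph{marking} of an $m$-pair $(\Lambda,A)$ on $L$ is a vector $v\in L$ that generates $L/\Lambda$ and is cyclic for $A$. The latter means that $v,Av,\dots,A^{k-1}v$ are linearly independent.

\begin{lemma}\label{l:mark}
Put $R=(mY)^{C}$, where $C$ is sufficiently large in terms of $k$. Let $(\Lambda,A)$ be an $m$-pair on $L\in X_k(Y)$, with $A$ invertible and $\|A\|<1$. Then it has $\gg R^k\varphi(m)/m$ markings of length at most $R$.
\end{lemma}

\begin{proof}
We first show that $A$ has a cyclic vector. If not, some eigenvalue $\alpha$ has an eigenspace of dimension at least $2$. Since $\alpha\ne0$ and all its conjugates have absolute value less than $1$, it is not an algebraic integer. Choose a prime $\mathfrak p$ of $\Q(\alpha)$ at which $\alpha^{-1}$ has positive valuation. The matrix $B-\alpha^{-1}E$ has rank at most $k-2$, and it is congruent to $B$ modulo $\mathfrak p$. But $B$ has rank at least $k-1$ modulo every prime, because $L/\Lambda$ is cyclic. This is a contradiction.

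Thus $\det(v,Av,\dots,A^{k-1}v)$ is a non-zero polynomial of degree $k$ in $v$. Take a reduced basis $b_1,\dots,b_k$ of $L$, so that $\prod|b_i|\asymp1$ and $|b_i|\ll Y^{k-1}$. Let $H_i$ be the largest multiple of $m$ not exceeding $R/(k|b_i|)$. For $C$ large we have $H_i\ge2km$ and $\prod H_i\gg R^k$. The vectors $\sum x_ib_i$ with $1\le x_i\le H_i$ have length at most $R$. A proportion exactly $\varphi(m)/m$ of them generate $L/\Lambda$. The polynomial vanishes on a proportion at most $k/\min H_i\le1/(2m)$. The lemma follows.
\end{proof}

Next we count marked pairs up to isomorphism, ignoring the Euclidean structure. Put
\[
\nu(L,\Lambda,A,v)=m^{k-1}\,\frac{|\det(v,Av,\dots,A^{k-1}v)|}{\covol L}.
\]
This does not depend on the Euclidean structure.

\begin{lemma}\label{l:classes}
Fix $m$ and $P$. There is an injective map from the isomorphism classes of marked $m$-pairs $(L,\Lambda,A,v)$ with characteristic polynomial $P$ to the ideals $I\subset\Z[t]$ containing $mP$, such that $[\Z[t]:I]=\nu(L,\Lambda,A,v)$.
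\end{lemma}

\begin{proof}
Put $V=L\otimes\Q$ and $w=mv\in\Lambda$. As $v$ is cyclic, the triple $(V,A,v)$ is determined by $P$ up to a unique isomorphism, so we regard it as fixed. Since $L=\Lambda+\Z v$, the class is determined by the lattice $\Lambda\subset V$.

Let $\Lambda^*=\Hom(\Lambda,\Z)$. As $\Lambda$ is free and $A\Lambda\subset\Lambda+\Z v$, we can choose $\ell\in\Lambda^*$ such that the map $S:x\mapsto Ax-\ell(x)v$ preserves $\Lambda$. Let $\chi\in\Z[t]$ be the characteristic polynomial of $S$. The maps $A$ and $S$ differ by a map with image in $\Q v$, so Cramer's rule gives
\[
u(t):=\adj(t-A)w=\adj(t-S)w\in\Lambda[t].
\]
We also have
\begin{equation}\label{e:rankone}
(t-S)u=\chi w,\qquad mP=m\chi-\ell(u),
\end{equation}
the second identity being the formula for the determinant of a rank one perturbation.

The $k$ coefficients of $u$ are obtained from $w,Aw,\dots,A^{k-1}w$ by a unitriangular substitution. They therefore span a sublattice of $\Lambda$ of index
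\[
\frac{m^k\,|\det(v,Av,\dots,A^{k-1}v)|}{m\covol L}=\nu.
\]
So $\xi\mapsto\xi(u)$ is an isomorphism from $V^*$ to the space $\Q[t]_{<k}$ of polynomials of degree less than $k$, and it takes $\Lambda^*$ to a subgroup $J$ of index $\nu$ in $\Z[t]_{<k}$. This isomorphism does not depend on $\Lambda$, so $J$ determines $\Lambda$.

Put $I=J\oplus\chi\Z[t]$. Since $\chi$ is monic of degree $k$, this subgroup has index $\nu$ in $\Z[t]$, and $I\cap\Z[t]_{<k}=J$. By \eqref{e:rankone} it contains $mP$. For $\xi\in\Lambda^*$ we have $t\,\xi(u)=(\xi\circ S)(u)+\xi(w)\chi\in I$, so $I$ is an ideal.
\end{proof}

\begin{lemma}\label{l:volume}
Let $A\in M_k(\R)$ and $v\in\R^k$ satisfy $\Delta:=|\det(v,Av,\dots,A^{k-1}v)|>0$, and let $r\le1$. The set
\[
\{g\in\SL_k(\R):\|gAg^{-1}\|\le r,\ |gv|\le R\}
\]
is empty if $\Delta>R^k$. Otherwise its volume is $\ll_kr^{\binom k2}R^k\Delta^{-1}(1+\log(R^k/\Delta))^{k-1}$.
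\end{lemma}

\begin{proof}
After a rotation we may assume that $v,Av,\dots$ generate the standard flag. Then $v\in\R e_1$ and $A_{ij}=0$ for $i>j+1$. Write $g=oua$, with $o$ orthogonal, $u$ upper unitriangular and $a$ positive diagonal. With the factors in this order, the Haar measure is a constant times $do\,du\,da$.

Put $H=aAa^{-1}$, $h_i=|H_{i+1,i}|$ and $b=|av|$. Then
\begin{equation}\label{e:krylov}
b^k\prod_{i=1}^{k-1}h_i^{k-i}=\Delta.
\end{equation}
The matrix $H'=uHu^{-1}$ has the same shape and the same subdiagonal as $H$, and $u$ fixes $e_1$. So on our set $b\le R$ and $h_i\le r\le1$. By \eqref{e:krylov} this forces $\Delta\le R^k$ and $h_i\ge\Delta/R^k$. The numbers $\log h_i$ are affine coordinates for $\log a$, so $a$ lies in a set of measure $\ll(1+\log(R^k/\Delta))^{k-1}$.

Now fix $a$, and let $u_1,\dots,u_k$ be the rows of $u$. Row $i+1$ of the identity $H'u=uH$ reads
\[
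\pm h_iu_i=u_{i+1}H-\sum_{j>i}H'_{i+1,j}\,u_j,\qquad|H'_{i+1,j}|\le r.
\]
Given $u_{i+1},\dots,u_k$, this confines the $k-i$ free entries of $u_i$ to a set of volume at most $(2r/h_i)^{k-i}$. By \eqref{e:krylov}, the product of these volumes is $(2r)^{\binom k2}b^k/\Delta$.
\end{proof}

We can now prove Proposition \ref{p:poly} for $s=0$. By Lemma \ref{l:mark}, the integral is bounded by a constant times $R^{-k}m/\varphi(m)$ times the integral over all of $X_k$ of the number of marked pairs with characteristic polynomial $P$, $\|A\|\le r$ and $|v|\le R$. Write $L=g\Z^k$ and unfold. Each isomorphism class consists of at most two $\SL_k(\Z)$-orbits of marked pairs on $\Z^k$, and the stabilizers are trivial. Each orbit contributes the volume in Lemma \ref{l:volume}, with $\Delta=\nu/m^{k-1}$. By Lemmas \ref{l:classes} and \ref{l:ideals},
\[
\int_{X_k(Y)}N_P(L;m,r)\,dL\ll(mY)^\eps m^{k-1}r^{\binom k2}\sum_{\substack{I\ni mP\\ [\Z[t]:I]\le m^{k-1}R^k}}\frac1{[\Z[t]:I]}\ll(mY)^\eps m^{k-1}r^{\binom k2}.
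\]

\subsection{Proof of Proposition \ref{p:poly} in the singular case}
Let $s\ge1$. We use induction on $k$. The matrix $A=0$ occurs only if $s=k$, and it contributes at most $\sigma_k(m)$, which is acceptable. In particular this settles the case $k=1$. It remains to count the pairs with $\dim\ker A=j$, for each $1\le j\le\min(s,k-1)$. Put $l=k-j$.

Let $L_1=L\cap\ker A$ and $\Lambda_1=\Lambda\cap\ker A$. Let $L_2$ and $\Lambda_2$ be the projections of $L$ and $\Lambda$ to $(\ker A)^\perp$. The groups $L_i/\Lambda_i$ are cyclic, of orders $m_i$ with $m_1m_2=m$. With respect to $\ker A\oplus(\ker A)^\perp$ we have
\[
A=\begin{pmatrix}0&C\\0&A_2\end{pmatrix},\qquad\|C\|\le r,\quad\|A_2\|\le r.
\]
Here $C$ is injective on $\ker A_2$, and $(\Lambda_2,A_2)$ is an $m_2$-pair on $L_2$ with characteristic polynomial $P/t^j$.

We first locate $h=\covol L_1$ and $L_2$. Every non-zero sublattice of $L\in X_k(Y)$ has covolume $\gg Y^{-k}$ in its span. In a reduced basis of $L$, the matrix of $mA$ has integer entries of size at most $(mY)^{O(1)}$, so Cramer's rule gives $h\le(mY)^{O(1)}$. A non-zero $y\in L_2$ gives a sublattice of $L$ of covolume $h|y|$. Hence, for some $Y'=(mY)^{O(1)}$,
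\begin{equation}\label{e:range}
1/Y'\le h\le Y',\qquad h^{1/l}L_2\in X_l(Y').
\end{equation}
We apply \eqref{e:unfold}, and replace the condition $L\in X_k(Y)$ by \eqref{e:range}.

Fix $h$, $L_2$, $m_1$, $m_2$ and $(\Lambda_2,A_2)$. There are at most $\sigma_j(m_1)$ choices for $\Lambda_1$. For each of them there are at most $|\Hom(\Lambda_2,L_1/\Lambda_1)|=m_1^l$ choices for $\Lambda$. So there are $\ll m_1^{k-1+\eps}$ possibilities for $\Lambda$. Whichever is chosen, the condition $A\Lambda\subset L_z$ says that
\begin{equation}\label{e:C}
C\in zA_2+\Hom(\Lambda_2,L_1).
\end{equation}

We now average the number of $C$ over $z$ and $L_1$. Let $\Lambda_0=\Lambda_2\cap\ker A_2$ have rank $i$, and write $\Lambda_2=\Lambda_0\oplus\Lambda'$. By \eqref{e:C}, the restriction $C_0$ of $C$ to $\Lambda_0$ is an injective homomorphism into $L_1$. In particular $i\le j$. Since $A_2$ maps $\Lambda'$ injectively into $L_2$, the map $z\mapsto zA_2|_{\Lambda'}$ is a surjective homomorphism of tori $\mathbb T\to\Hom(\Lambda',\R^j/L_1)$. For fixed $L_1$ and $C_0$, the average over $z$ of the number of $C$ is therefore $h^{-(l-i)}$ times the volume of the set of values that $C$ can take on a basis of $\Lambda'$, subject to $\|C\|\le r$. The projection of $\Lambda'$ orthogonal to $\ker A_2$ has covolume $\covol\Lambda_2/\covol\Lambda_0$. So this average is
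\[
\ll h^{-(l-i)}\Big(r^{l-i}\,\frac{\covol\Lambda_2}{\covol\Lambda_0}\Big)^j.
\]
We sum over $C_0$ and average over $L_1$ by Lemma \ref{l:mean}. As $\covol\Lambda_2=m_2/h$, the average number of $C$ is
\[
\ll h^{-l}(r^l\covol\Lambda_2)^j=r^{jl}m_2^jh^{-k}.
\]

The factor $h^{-k}$ cancels the factor $h^k$ in \eqref{e:unfold}, so the integral over $h$ contributes $2\log Y'$. The sum over $(\Lambda_2,A_2)$ and the integral over $L_2$ are bounded by the induction hypothesis. In total, the pairs with $\dim\ker A=j$ contribute
\[
\ll(mY)^\eps\sum_{m_1m_2=m}m_1^{k-1}\cdot r^{jl}m_2^j\cdot m_2^{l-1}r^{\binom l2-\binom{s-j}2}\ll(mY)^\eps m^{k-1}r^{\binom k2-\binom j2-\binom{s-j}2}.
\]
Since $\binom j2+\binom{s-j}2\le\binom s2$, Proposition \ref{p:poly} follows. \qed

\section{The main theorem and its applications}

\subsection{Notation}
From now on $G=\SL_n(\R)$, $X=X_n$ and $X(Y)=X_n(Y)$. Let $\g$ be the Lie algebra of $G$, and put $d=n^2-1$ and $r_0=\frac1{10}$. Write $U(r)=\{g\in G:\|g-1\|\le r\}$. This set has volume $\asymp r^d$ for $r\le\frac12$.

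Put $(\pi(g)f)(x)=f(g^{-1}x)$ and $\pi(\psi)=\int\psi(g)\pi(g)\,dg$. Let $\delta_g$ be the point mass at $g$. For $Z\in\g$ put $(Z\psi)(g)=\frac{d}{d\tau}\psi(\exp(-\tau Z)g)|_{\tau=0}$, so that $\pi(Z\psi)=d\pi(Z)\pi(\psi)$.

\begin{definition}
A \emph{bump of scale} $r\le r_0$ is a smooth real function $\psi$ on $G$, supported in $U(2r)$, such that $|Z_1\cdots Z_j\psi|\le C_jr^{-d-j}$ for all $j\ge0$ and all $Z_1,\dots,Z_j\in\g$ of norm at most $1$. Estimates for bumps may depend on the constants $C_j$.
\end{definition}

The nilpotent matrices of rank one span $\g$. We fix a basis $(Z_\alpha)$ of $\g$ consisting of such matrices, with coordinate functions $z_\alpha$. Let $\kappa$ be a smooth real function supported in the unit ball of $\g$. Define $\kappa_r$ on $G$ by
\[
\int_G\kappa_r(g)F(g)\,dg=\int_\g\kappa(Z)F(\exp rZ)\,dZ
\]
for all continuous $F$. Define $\kappa_r^\alpha$ in the same way from $z_\alpha\kappa$. These are bumps of scale $r$, with constants depending only on $\kappa$. Differentiating under the integral sign, we find that on smooth vectors
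\begin{equation}\label{e:deriv}
\frac{\partial}{\partial r}\pi(\kappa_r)=\sum_\alpha\pi(Z_\alpha\kappa_r^\alpha)=\sum_\alpha\pi(\kappa_r^\alpha)\,d\pi(Z_\alpha).
\end{equation}

\subsection{Some facts on Hecke operators}
Let $T_mf(L)$ be the average of $f(m^{-1/n}\Lambda)$ over all sublattices $\Lambda\subset L$ of index $m$. Let $T_m^\cyc f(L)$ be the average over those for which $L/\Lambda$ is cyclic. The number of these is
\[
c(m)=m^{n-1}\prod_{p\mid m}\frac{1-p^{-n}}{1-p^{-1}}\ge m^{n-1}.
\]
Both operators commute with $\pi$, preserve integrals, and are contractions on $L^2(X)$ and $L^\infty(X)$.

Let $\cH\subset L^2(X)$ be the space of functions of mean zero. By \cite{COU}, the norm of $T_m^\cyc$ on $\cH$ is $O(m^{-1/2+\eps})$ for $n\ge3$. For $n=2$ it is $O(m^{-1/2+\theta+\eps})$, where $\theta=7/64$ is admissible by \cite{KS}. We only need the weaker bound
\begin{equation}\label{e:cou}
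\|T_m^\cyc\|_{\cH\to\cH}\ll m^{-1/4+\eps}\le m^\eps\rho^\beta.
\end{equation}

\begin{lemma}\label{l:hecke}
We have $T_m=\sum_{a\mid m}w_aT_a^\cyc T_{m/a}$, where $0\le w_a\ll m^\eps a/m$.
\end{lemma}

\begin{proof}
Count each $\Lambda$ of index $m$ once for each of the $m$ characters of $L/\Lambda$. The kernel of such a character is a lattice $\Lambda'\supset\Lambda$ with $L/\Lambda'$ cyclic of some order $a\mid m$. Each such $\Lambda'$ is the kernel of $\varphi(a)$ characters. This gives the identity with
\[
w_a=\frac{\varphi(a)\,c(a)\,\sigma_n(m/a)}{m\,\sigma_n(m)}.\qedhere
\]
\end{proof}

\subsection{Statement of the main theorem}
The operator $T_m\pi(\psi)$ has the kernel
\[
K_\psi(L,x)=\frac1{\sigma_n(m)}\sum_{[L:\Lambda]=m}\ \sum_{\substack{h\in G\\hx=m^{-1/n}\Lambda}}\psi(h)\qquad(L,x\in X).
\]
Its mean value in $x$ is $\int\psi$. The kernel $K_\psi^\cyc$ of $T_m^\cyc\pi(\psi)$ is given by the analogous formula. Note that
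\[
K_\psi(\Z^n,g\Z^n)=\frac1{\sigma_n(m)}\sum_{\substack{B\in M_n(\Z)\\ \det B=m}}\psi(m^{-1/n}Bg^{-1})
\]
is a weighted count of the integral approximations to $g$.

\begin{theorem}\label{t:main}
Let $n\ge2$ and $\eps>0$, and let $\cC\subset X$ be compact. Let $\psi$ be a bump of scale $r$, where $m^\eps\rho\le r\le r_0$. Then for all $L\in\cC$,
\begin{align}
\Big\|K^\cyc_\psi(L,\cdot)-\int\psi\Big\|_{L^2(X)}&\ll_{\cC,\eps}m^\eps(\rho/r)^\beta,\label{e:L2}\\
\Big\|K_\psi(L,\cdot)-\int\psi\Big\|_{L^1(X)}&\ll_{\cC,\eps}m^\eps(\rho/r)^\beta.\label{e:L1}
\end{align}
\end{theorem}

We prove \eqref{e:L2} in Section \ref{s:amp}. To deduce \eqref{e:L1}, it suffices to bound $T_m\pi(\psi)f(L)$ for $f\in\cH$ with $|f|\le1$. For each $a\mid m$ we have
\[
T_a^\cyc\pi(\psi)T_{m/a}f(L)\ll m^\eps\big(a^{-1/(n+1)}/r\big)^\beta.
\]
This follows from \eqref{e:L2}, applied with $a$ in place of $m$, if $r\ge a^{\eps-1/(n+1)}$. Otherwise it follows from the trivial bound $O(1)$. Summing with the weights of Lemma \ref{l:hecke} gives \eqref{e:L1}.

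\subsection{Almost covering}\label{s:cover}
We now deduce Theorem A. We may assume that $\eps<\delta$ and that $m$ is large. Put $r=c\,m^\delta\rho$, where $c=c(\Omega)\le r_0$ satisfies $2c\|g\|\le1$ on $\Omega$. Let $\psi$ be a bump of scale $r$ with integral $1$. By \eqref{e:L2}, the set of $x\in X$ with $K^\cyc_\psi(\Z^n,x)=0$ has measure $\ll m^{-2\beta\delta+2\eps}$. The same bound holds for its preimage in $\Omega$, since the map $\Omega\to X$ has fibres of bounded size.

For any other $g\in\Omega$, there are $h\in U(2r)$ and $\Lambda\subset\Z^n$ with $hg\Z^n=m^{-1/n}\Lambda$. Then $B=m^{1/n}hg$ is integral of determinant $m$, and $\|m^{-1/n}B-g\|\le2r\|g\|\le m^\delta\rho$. \qed

\subsection{The Wasserstein distance}\label{s:transport}
We next deduce Theorem B. A ball of radius $t\le1$ in $X$ has measure $O(t^d)$. So at least half of the mass of $\mu$ lies at distance $\gg\sigma_n(m)^{-1/d}$ from the support of $\mu_{m,L}$. This proves the lower bound.

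For the upper bound we use Kantorovich--Rubinstein duality: $W_1(\mu_{m,L},\mu)$ is the supremum of $|T_mf(L)|$ over the bounded $1$-Lipschitz functions $f$ of mean zero. The distance from $\Z^n$ is $O(\log Y)$ on $X(Y)$, and the complement of $X(Y)$ has measure $O(Y^{-n})$. Hence these functions satisfy $\|f\|_2\ll1$. After convolving with an approximate identity and dividing by a constant, we may therefore assume that $f$ belongs to the class $\mathcal F$ of bounded smooth vectors in $\cH$ with
\[
\|f\|_2\le1,\qquad\|d\pi(Z)f\|_\infty\le\|Z\|\quad(Z\in\g).
\]

Fix $\kappa$ with integral $1$, and put $s=m^\eps\rho$. For large $m$ and $f\in\mathcal F$ we have $\|f-\pi(\kappa_s)f\|_\infty\ll s$. The functions $d\pi(Z_\alpha)f$ lie in $\cH$ and have bounded norm. So the second form of \eqref{e:deriv}, together with \eqref{e:L2} for $\beta=1$, gives
\begin{align*}
|T_m^\cyc f(L)|&\ll s+|T^\cyc_m\pi(\kappa_{r_0})f(L)|+\sum_\alpha\int_s^{r_0}|T_m^\cyc\pi(\kappa_r^\alpha)\,d\pi(Z_\alpha)f(L)|\,dr\\
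&\ll m^\eps\rho+m^\eps\int_s^{r_0}\frac\rho r\,dr\ll m^{2\eps}\rho.
\end{align*}
For bounded $m$ the resulting bound is trivial. The Hecke operators preserve $\mathcal F$, so Lemma \ref{l:hecke} gives
\[
|T_mf(L)|\ll m^\eps\sum_{a\mid m}\frac am\,a^{-1/(n+1)}\ll m^{2\eps}\rho.
\]
This completes the proof of Theorem B. \qed

\section{Amplification}\label{s:amp}
It remains to prove \eqref{e:L2}. We fix a small $\eta$ with $0<\eta\le\eps$, and write $T=T_m^\cyc$. Implied constants may now depend on $\eta$ and on the compact sets involved, except that those in the exponents $O(\eta)$ are absolute.

\subsection{Test functions}
For real $\psi\in C_c(G)$ and $L\in X$, let $\|\psi\|_L$ be the norm of the functional $f\mapsto T\pi(\psi)f(L)$ on $\cH$. This is the left side of \eqref{e:L2}. For compact $\cC\subset X$ put
\[
\|\psi\|_\cC^2=\int_\cC\|\psi\|_L^2\,dL=\|1_\cC\,T\pi(\psi)\|_{\rm HS}^2,
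\]
where the Hilbert--Schmidt norm is that of an operator from $\cH$ to $L^2(X)$. Since $T$ commutes with $\pi$, we have
\begin{equation}\label{e:basic}
\|\delta_g*\psi\|_{gL}=\|\psi\|_L,\qquad\|\psi*\psi'\|_L\le\|\psi\|_L\|\psi'\|_1.
\end{equation}
If $L$ and the support of $\psi$ lie in fixed compact sets, then $|\pi(\psi)Tf(L)|\ll\|\psi\|_\infty\|Tf\|_2$. In that case
\begin{equation}\label{e:trivial}
\|\psi\|_L\ll\|\psi\|_\infty\|T\|_{\cH\to\cH}\le\|\psi\|_\infty.
\end{equation}

The results of Section \ref{s:count} enter through the next lemma.

\begin{lemma}\label{l:second}
If $\psi$ is a bump of scale $r\in[\rho,r_0]$, then $\|\psi\|_{X(Y)}\ll(mY)^\eta$.
\end{lemma}

\begin{proof}
Opening the square and unfolding gives
\[
\|\psi\|_L^2\le\|K^\cyc_\psi(L,\cdot)\|_2^2=\frac1{c(m)^2}\sum_{\Lambda,\Lambda'}\ \sum_{\substack{h\in G\\h\Lambda=\Lambda'}}\int_G\psi(g)\psi(hg)\,dg,
\]
where $L/\Lambda$ and $L/\Lambda'$ are cyclic of order $m$. The integral is $O(r^{-d})$. It vanishes unless $\|h-1\|\le4r/(1-2r)\le5r$. Moreover $(\Lambda,h-1)$ is an $m$-pair on $L$, and it determines $\Lambda'$. Hence $\|\psi\|_L^2\ll m^{2-2n}r^{-d}N(L;m,5r)$. Now apply Proposition \ref{p:count}.
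\end{proof}

Put $J=\lceil n/\eta\rceil$. For the rest of the paper we choose $\kappa$ so that $\int\kappa(Z)Q(Z)\,dZ=Q(0)$ for every polynomial $Q$ of degree less than $J$. Convolution with $\kappa_s$ then reproduces any function that is smooth at a slightly larger scale.

\begin{lemma}\label{l:reproduce}
Let $\psi$ be a bump of scale $r\in[\rho,r_0]$. Let $g\in G$ and $0<s\le r_0$ satisfy $s\|\Ad g^{-1}\|\ll m^{-\eta}r$. Then for $L$ in a fixed compact set,
\[
\|\psi\|_L\le\|\kappa_s*\delta_g*\psi\|_{gL}+O(m^{-1}).
\]
\end{lemma}

\begin{proof}
We have
\[
(\delta_{g^{-1}}*\kappa_s*\delta_g*\psi)(h)=\int_\g\kappa(Z)\,\psi\big(\exp(-s\Ad(g^{-1})Z)\,h\big)\,dZ.
\]
Expand the last factor in $Z$ by Taylor's theorem. The terms of degree less than $J$ integrate to $\psi(h)$. The remainder is $\ll r^{-d}m^{-\eta J}\le m^{-1}$, because $r^{-d}\le m^{n-1}$. So the left side equals $\psi+E$, where $E$ is supported in a fixed compact set and $\|E\|_\infty\ll m^{-1}$. The lemma follows from \eqref{e:basic} and \eqref{e:trivial}.
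\end{proof}

\subsection{Almost orthogonal translates}
Let $Z$ be one of the $Z_\alpha$, let $\psi$ be a bump of scale $r$, and put $\phi=rZ\psi$. Then $\phi$ is also a bump of scale $r$. Fix a basis of $\R^n$ in which $Z$ is the matrix unit $E_{12}$. All matrices in this subsection are written in that basis. Put
\[
u(t)=1+t_2E_{12}\quad(n=2),\qquad u(t)=1+t_2E_{12}+t_3E_{13}\quad(n\ge3).
\]
Thus $u$ is a homomorphism from $\R^{2\beta}$ to $G$, and its image commutes with $Z$.

\begin{lemma}\label{l:orth}
We have $\|\pi(\phi)^*\pi(u(t))\pi(\phi)\|\ll(1+|t|)^{-2}$.
\end{lemma}

\begin{proof}
The bound $O(1)$ is clear, so let $|t|\ge1$. Choose $j$ with $|t_j|$ maximal, and let $W\in\g$ be the trace-free part of $E_{j2}/t_j$. A direct computation gives
\[
\Ad(u(t))W=W+Z,\qquad[Z,W]=cZ,
\]
where $c=1/t_2$ if $j=2$ and $c=0$ if $j=3$. Both $\|W\|$ and $|c|$ are $O(|t|^{-1})$.

Write $u$, $Z$ and $W$ for the operators by which $u(t)$, $Z$ and $W$ act on smooth vectors. Then $Zu=uW-Wu$, and so
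\[
Z^2u=(Zu)W-W(Zu)-cZu=uW^2-2WuW+W^2u-c(uW-Wu).
\]
For unit vectors $f,f'$ we have
\[
\langle u\pi(\phi)f,\pi(\phi)f'\rangle=-r^2\langle Z^2u\,\pi(\psi)f,\pi(\psi)f'\rangle.
\]
We substitute the previous formula and use
\[
|\langle W^auW^b\pi(\psi)f,\pi(\psi)f'\rangle|\le\|W^a\psi\|_1\|W^b\psi\|_1\ll(r|t|)^{-a-b}.
\]
Every resulting term is $O(|t|^{-2})$.
\end{proof}

\begin{proposition}\label{p:amp}
Let $\cC\subset X$ be compact and let $\rho\le r\le r_0$. Then $\|\phi\|_\cC\ll m^{O(\eta)}(\rho/r)^\beta$.
\end{proposition}

\begin{proof}
Put $R=m^{-\eta}r/\rho$. If $R<1$ the claim follows from Lemma \ref{l:second}, so let $R\ge1$. Let $\mathcal T$ be the set of integer points in $[0,R]^{2\beta}$, so that $|\mathcal T|\asymp R^{2\beta}$. For $t\in\mathcal T$ put
\[
g_t=R^{1/n}\diag(R^{-1},1,\dots,1)\,u(t)\in G.
\]
Then $\|g_t\|\ll R^{1/n}$ and $\|g_t^{-1}\|\ll R^{1-1/n}$. Hence $\rho\|\Ad g_t^{-1}\|\ll\rho R=m^{-\eta}r$, and all the sets $g_t\cC$ lie in $X(Y)$ for some $Y\ll m$.

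Apply Lemma \ref{l:reproduce} to $\phi$, with $g=g_t$ and $s=\rho$. Square, integrate over $L\in\cC$ and sum over $t$. With $S=1_{X(Y)}T\pi(\kappa_\rho)$, this gives
\begin{equation}\label{e:amp}
|\mathcal T|\,\|\phi\|_\cC^2\ll\sum_{t\in\mathcal T}\|S\pi(g_t)\pi(\phi)\|_{\rm HS}^2+|\mathcal T|\,m^{-2}.
\end{equation}

Define $M:\cH^{\mathcal T}\to\cH$ by $M((f_t))=\sum_t\pi(g_t)\pi(\phi)f_t$. The sum in \eqref{e:amp} equals $\|SM\|_{\rm HS}^2$, which is at most $\|S\|_{\rm HS}^2\|M^*M\|$. By Lemma \ref{l:second} we have $\|S\|_{\rm HS}\ll m^{O(\eta)}$. The $(t,t')$ block of $M^*M$ is $\pi(\phi)^*\pi(u(t'-t))\pi(\phi)$. Since $2\beta\le2$, Schur's test and Lemma \ref{l:orth} give
\[
\|M^*M\|\ll\max_t\sum_{t'\in\mathcal T}(1+|t'-t|)^{-2}\ll\log(2R).
\]
Therefore $\|\phi\|_\cC^2\ll m^{O(\eta)}R^{-2\beta}$, as required.
\end{proof}

\subsection{The endgame}
Let $\psi$, $r$, $\cC$ and $L$ be as in Theorem \ref{t:main}. Put $s=m^{-\eta}r$, so that $\rho\le s\le r_0$, and put $\cC'=U(\frac12)\cC$. The first form of \eqref{e:deriv} gives
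\[
\|\kappa_s\|_{\cC'}\le\|\kappa_{r_0}\|_{\cC'}+\sum_\alpha\int_s^{r_0}\|yZ_\alpha\kappa_y^\alpha\|_{\cC'}\,\frac{dy}y.
\]
The first term is $\ll m^\eta\rho^\beta$ by \eqref{e:trivial} and \eqref{e:cou}. Proposition \ref{p:amp} applies to the integrand. We obtain
\[
\|\kappa_s\|_{\cC'}\ll m^{O(\eta)}(\rho/r)^\beta.
\]

Finally we remove the average over the base lattice. The map $g\mapsto gL$ from $U(\frac12)$ to $\cC'$ has fibres of bounded size. So there is some $g\in U(\frac12)$ with $\|\kappa_s\|_{gL}\ll\|\kappa_s\|_{\cC'}$. Lemma \ref{l:reproduce} applies to this $g$, and together with \eqref{e:basic} it gives
\[
\|\psi\|_L\le\|\kappa_s\|_{gL}\|\psi\|_1+O(m^{-1})\ll m^{O(\eta)}(\rho/r)^\beta.
\]
Taking $\eta$ small in terms of $\eps$ proves \eqref{e:L2}, and with it Theorem \ref{t:main}. \qed

\end{document}
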